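\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{propdef}[thm]{Proposition--Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cG}{\mathcal G}
\newcommand{\bG}{\overline{\mathcal G}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\fs}{\mathfrak s}
\newcommand{\gv}{\operatorname{gv}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\he}{\hat e}

\begin{document}

\title[Conformal spaces of leaves]{Mostow rigidity for spaces of leaves\\
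and the Godbillon--Vey class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Godbillon--Vey class of a transversely conformal foliation of
codimension $q\ge 2$ is carried by the images of morphisms coming from the
spheres at infinity of hyperbolic orbifolds of finite volume. It follows that
every homeomorphism between two such spaces of leaves is conformal on an open
set carrying the class, and that the class is a topological invariant. This
applies to all transversely holomorphic foliations of complex codimension one.
For arbitrary smooth foliations of codimension $q$ we prove invariance under
homeomorphisms of transverse class $W^{1,q}$ with almost everywhere non-zero
Jacobian.
\end{abstract}

\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{Introduction.}

Our starting point is the paper \cite{P} of J.~Pradines, which builds on those
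of van Est \cite{vE} and Haefliger \cite{H}. There a space of leaves is given
by a groupoid, regarded as an atlas. A morphism is a fraction whose denominator
is an equivalence, and the reduced fractions are the bibundles of Haefliger,
Hilsum and Skandalis \cite{HS}. The construction also makes sense with
continuous functors. Two smooth spaces of leaves may then be homeomorphic
without being diffeomorphic, and one wants to know how much of the smooth
transverse structure a homeomorphism has to respect.

The traditional test is the Godbillon--Vey class $GV$ \cite{GV}. Its definition
uses two derivatives of the holonomy, and its topological invariance is an old
question (see \cite{Gh1} and \cite[Question 28]{Nv}). Raby \cite{R} proved
invariance under $C^1$ conjugacies in every codimension. In codimension one,
Hurder and Katok \cite{HK} reached absolutely continuous conjugacies, and Eskif
and Rebelo \cite{ER} treated homeomorphisms for certain non-discrete analytic
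actions on the circle. Ghys \cite{Gh1} showed that invariance fails in the
piecewise smooth category. In codimension $q\ge2$ we know of no general
invariance theorem going beyond Raby's. For transversely holomorphic
foliations the class is known to be constant along smooth deformations
\cite{As}.

Here we answer the question, with no hypothesis on the homeomorphism, for
\emph{transversely conformal} foliations of codimension $q\ge2$. These are the
foliations whose holonomy consists of conformal maps between open sets of
$\R^q$. The model is the space of orbits $S^q/\Lambda$ of a lattice $\Lambda$
of isometries of hyperbolic $(q+1)$-space. For a cocompact lattice, $GV$ is a
non-zero multiple of the volume \cite{Y,As}. Our main result says that this
model is present wherever the class is.

\begin{thmA}
Let $\cG$ be a countably generated pseudogroup of conformal maps on $T$, in
dimension $q\ge2$, and let $\bG$ be its closure. The Godbillon--Vey class of
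$\cG$ is carried by the union of the images of the \'etale morphisms
$S^q/\Lambda\dashrightarrow T/\bG$, where $\Lambda$ runs over the lattices of
the M\"obius group.
\end{thmA}

The terms are defined in sections \ref{s:atlas} and \ref{s:measure}. No
hypothesis of compactness, minimality, expansion or discreteness is made.

\begin{thmB}
Let $h$ be a homeomorphism sending the leaves of $\cF$ onto those of $\cF'$,
where both foliations are transversely conformal of codimension $q\ge 2$. Then:
\begin{itemize}
\item[(i)] $h$ is transversely conformal on an open saturated set which carries
$GV(\cF)$, hence everywhere if $\cF$ is minimal and $GV(\cF)\ne0$;
\item[(ii)] $h^*GV(\cF')=GV(\cF)$.
\end{itemize}
\end{thmB}

Statement (i) extends the rigidity theorem of Mostow and Prasad, which is used
in its proof, to these spaces of leaves. Part of the argument for (ii) needs no
conformal structure, and gives the analogue in every codimension of the theorem
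of Hurder and Katok.

\begin{thmC}
For arbitrary smooth foliations of codimension $q$, the Godbillon--Vey class is
invariant under conjugacies which are transversely of class $W^{1,q}_{\rm loc}$
with almost everywhere non-zero Jacobian. This includes the transversely
bi-Lipschitz and quasiconformal ones.
\end{thmC}

The question remains open for arbitrary homeomorphisms between non-conformal
foliations of codimension $q\ge2$. Theorems A and B say nothing about
codimension one, where (i) is false.

Our policy is to read a homology class of the space of leaves in two ways, on
the bundle of $2$-jets. It defines a stationary family of paths in the leaves,
along which the holonomy contracts. It also maps each leaf to hyperbolic space,
with a degree when this map is proper. If the action on jets is recurrent, the
paths produce flows in the closure of the holonomy. If it is wandering, a
non-zero degree allows a chart to be continued to the whole sphere.

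Several ingredients have a history. The localization of $GV$ on saturated sets
is due to Duminy and to Heitsch and Hurder \cite{HH}, and its relation to
contraction is the subject of \cite{HL}. Flows in the closure of a pseudogroup
go back to Shcherbakov and Nakai \cite{Nk}; see also \cite{LR}. Magnification
at density points is used as by Sullivan \cite{S}. The closest precedents for
section \ref{s:wander} are in dimension one, where Ghys \cite{Gh2} builds
projective structures from contractions and Deroin \cite{D} shows that locally
discrete expanding analytic groups are Fuchsian up to finite covers.

Manifolds are second countable, and no distinction is made between a
pseudogroup and its groupoid of germs. Pseudogroups preserve the orientation.
The general case follows by passing to the orientation cover, which loses no
real cohomology.

\section{Conformal atlases and hyperbolic morphisms.}\label{s:atlas}

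We assume $q\ge2$, except in section \ref{s:measure} and in Theorem C. Let $G$
be the group of orientation preserving M\"obius transformations of
$S^q=\R^q\cup\{\infty\}$. We denote by $\ell_x$ the translation by $x$, and by
$|g'|$ the ratio of the differential of a conformal map $g$. Conformal maps are
holomorphic if $q=2$, and are restrictions of elements of $G$ if $q\ge3$. In
both cases they are analytic and satisfy Koebe's theorem:

\smallskip
(K) \emph{The conformal embeddings $\alpha$ of a given ball $B(0,r)$ into
$\R^q$ with $\alpha(0)=0$ and $D\alpha(0)=I$ form a compact family. Any
sequence of such embeddings with $r\to\infty$ tends to the identity, uniformly
on compact sets.}
\smallskip

A \emph{conformal atlas} is a countably generated pseudogroup $\cG$ of
conformal maps on a disjoint union $T$ of open sets of $\R^q$. Its
\emph{closure} $\bG$ is the smallest pseudogroup which contains $\cG$ and
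contains every conformal map that is a locally uniform limit of its elements.

\begin{defn}
Let $\mathcal S$ be $\cG$ or $\bG$. An \emph{$\mathcal S$-structure} $\sigma$
on an open set $U\subset S^q$ is a maximal family of conformal embeddings
$\kappa:W\to T$, called \emph{charts}, whose domains cover $U$ and whose
changes of charts $\kappa'\kappa^{-1}$ lie in $\mathcal S$. If $f$ is
conformal, $f^*\sigma$ has the charts $\kappa f$.
\end{defn}

Suppose that $U=S^q$ and that $\sigma$ is invariant under a discrete group
$\Lambda\subset G$. The germs of charts carry commuting actions of $\Lambda$
and $\mathcal S$, and the second one is principal. They therefore form an
irreducible fraction in the sense of \cite{P}. We call it an \emph{\'etale
morphism} $S^q/\Lambda\dashrightarrow T/\mathcal S$. Its \emph{image} is the
union of the images of the charts.

\begin{defn}
Such a morphism is \emph{hyperbolic} if $\Lambda$ is a lattice and
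$\mathcal S=\bG$. The union of the images of all hyperbolic morphisms is an
open saturated set, denoted by $\boxed{V=V(\cG)}$\,.
\end{defn}

Note that the elements of $G$ preserving a given $\bG$-structure on $S^q$ form
a closed subgroup, and that $G$ contains lattices.

\section{The Godbillon--Vey class as a measure.}\label{s:measure}

In this section $\cG$ is any smooth pseudogroup on an oriented $q$-manifold
$T$, and $\cG_k$ is the manifold of strings of $k$ composable germs. We recall
four facts about \'etale groupoids.

\begin{itemize}
\item[(a)] $H^{2q+1}(B\cG;\R)$ is the dual of the groupoid homology
$H_{q+1}(\cG;\R)$. This duality depends only on the topological groupoid and
the orientation \cite{CM1,Mo}.
\item[(b)] In the de Rham resolution a class $z\in H_{q+1}(\cG;\R)$ is
represented by $(w,w_1,\dots)$. Here $w$ is a smooth function on $\cG_{q+1}$
and $w_1$ a $1$-form on $\cG_{q+2}$, both with compact support, with
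$\partial w=0$ and $dw=\pm\partial w_1$. A cocycle $\Phi$ on $\cG_{q+1}$ with
values in $q$-forms defines a class whose value on $z$ is $\int w\,\Phi$
\cite{CM1,CM2}.
\item[(c)] As a cycle with continuous coefficients, $w$ represents the image of
$z$ under the inclusion of the constant sheaf in the sheaf of continuous
functions. So, for a cocycle $\Phi$ with values in Radon measures,
$\int w\,\Phi$ depends only on $z$ and $\Phi$, and not on the smooth structure
used to find $w$.
\item[(d)] Up to a universal sign, $GV$ is the class of
$v\cup dv\cup\dots\cup dv$, with $q$ factors $dv$, where
$v(g,x)=\log\det Dg(x)$ \cite{Bo,CM2}. The class of a foliation is induced from
that of its holonomy pseudogroup.
\end{itemize}

Fix $z$ and $w$. Call a cocycle $u:\cG\to\R$ \emph{admissible} if it is
continuous and of class $W^{1,q}_{\rm loc}$. Let $E\subset T$ be a saturated
Borel set, $u_0$ a locally bounded Borel cocycle, and $u_1,\dots,u_q$
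admissible cocycles. We put
\[
\Psi_E(u_0,\dots,u_q)=\int 1_E\,w\;u_0\cup du_1\cup\dots\cup du_q,
\qquad \Psi=\Psi_T .
\]
Since $\partial w=0$, coboundaries contribute nothing to such integrals.

\begin{defn}
An open saturated set $O$ \emph{carries} $GV$ if $\Psi_E(v,\dots,v)=0$ for
every $z$ and every saturated Borel set $E$ disjoint from $O$.
\end{defn}

For $1$-cocycles $\alpha$, $\beta$ with values in forms of degrees $a$, $b$,
direct expansion gives
\begin{equation}\label{e:comm}
\alpha\cup\beta+(-1)^{ab}\beta\cup\alpha=-\delta(\alpha\wedge\beta).
\end{equation}

\begin{prop}\label{p:sym}
\begin{itemize}
\item[(i)] $\Psi$ is symmetric in $q+1$ admissible cocycles.
\item[(ii)] $\Psi_E(u_0,\dots,u_q)=0$ if there is a Borel function $f$ such
that $u_0(g,x)=f(gx)-f(x)$ almost everywhere on $E$.
\item[(iii)] If two admissible cocycles $u$, $u'$ differ almost everywhere by
the coboundary of a Borel function, then $\Psi(u,\dots,u)=\Psi(u',\dots,u')$.
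\end{itemize}
\end{prop}

\begin{proof}
(i) Symmetry in the last $q$ arguments follows from \eqref{e:comm}. Consider
the cocycle $\psi=u_0\cup u_1\cup du_2\cup\dots\cup du_q$. In the sense of
distributions,
\[
d\psi=(du_0\cup u_1+u_0\cup du_1)\cup du_2\cup\dots\cup du_q ,
\]
as one sees by smoothing the $u_i$. Moreover
$\int w\,d\psi=-\int dw\wedge\psi=\pm\int w_1\wedge\delta\psi=0$. By
\eqref{e:comm} we may replace $du_0\cup u_1$ by $-u_1\cup du_0$. This gives
symmetry in the first two arguments.

(ii) If $f$ is bounded, we are integrating the coboundary of
$1_Ef\cup du_1\cup\dots\cup du_q$. In general, truncate $f$ between $-N$ and
$N$. This does not increase $|\delta f|$, so dominated convergence applies.

(iii) By (i) and (ii) the arguments may be changed one at a time.
\end{proof}

For a conformal atlas we have $v=qc$, where $c(g,x)=\log|g'(x)|$. We use the
normalization
\[
\boxed{\gv(E)=\frac1{q!}\,\Psi_E(c,\dots,c)}\,.
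\]

\section{Jets, and the degree of a leaf.}\label{s:jets}

\begin{conv}\label{conv}
Until the end of section \ref{s:wander} we fix a conformal atlas, a class $z$
and a representative. Only a relatively compact part of $T$ is involved, so we
restrict $\cG$ and take $T$ to be a bounded open set of $\R^q$. Let
$\cK\subset\cG$ be a compact symmetric set containing all edges of the
simplices in the support of $w$. The arrows of $\cK$ extend, within $\cG$, to
balls of a fixed radius, with uniform bounds on derivatives.

The points with non-trivial isotropy form a null set, by analyticity, and
statements about typical points exclude them. An arrow is then determined by
its ends, and we write $c(y,y')$. Thus $w$ is a bounded function of
$(q+2)$-tuples of points of an orbit. It is a cycle on each orbit, and each
point lies in a bounded number of its simplices.
\end{conv}

Let $J=\{\theta\in G:\theta(0)\in T\}$. An element of $J$ is determined by its
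$2$-jet at $0$, and has coordinates $(x,t,R,p)$ given by
\[
x=\theta(0),\qquad D\theta(0)=e^tR,\quad R\in SO(q),\qquad
p=\nabla\log|(\theta^{-1})'|(x).
\]
A conformal germ $g$ at $x$ acts on $\theta$ through its osculating M\"obius
map, which differs from $g$ by $O(|y-x|^3)$ at a point $y$. Under this action
\begin{equation}\label{e:act}
x\mapsto gx,\qquad t\mapsto t+c(g,x),\qquad
p\mapsto {}^tDg(x)^{-1}\bigl(p-\nabla c(g,x)\bigr).
\end{equation}
The stabilizer $P$ of $0$ in $G$ acts on the right and commutes with $\cG$. It
is generated by the rotations, the dilations $a_\tau(u)=e^\tau u$, and the
elements $n_b$ with coordinates $(0,0,I,b)$. We have
\[
\theta a_\tau=(x,t+\tau,R,p),\qquad \theta n_b=(x,t,R,p+e^{-t}Rb),\qquad
n_ba_\tau=a_\tau n_{e^\tau b}.
\]
The map $b\mapsto n_b(\infty)$ is a homeomorphism of $\R^q$ onto
$S^q\setminus\{0\}$. Both actions preserve $dx\,dt\,dR\,dp$, which is a Haar
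measure of $G$. The pseudogroup also acts on the space $\cA$ of pairs
$\xi=(x,p)$, preserving $d\xi=dx\,dp$. We write $J(E)$ for the part of $J$
above $E$, and $Z_C$ for the set $\{|t|\le C,\ |p|\le C\}$, which has finite
measure.

\begin{prop}[Hopf decomposition]\label{p:hopf}
There is a saturated Borel set $D\subset T$ with the following properties.
\begin{itemize}
\item[(i)] Each orbit in $J(D)$ meets each $Z_C$ in a finite set, and there is
a Borel fundamental domain. So $\Omega=J(D)/\cG$ is a measure space on which
$P$ acts preserving the measure.
\item[(ii)] For every Borel set $Y\subset J(T\setminus D)$, the orbit of almost
every point of $Y$ meets $Y$ in an infinite set.
\end{itemize}
\end{prop}

\begin{proof}
Put $f(\ell_x\pi)=\exp(-C\operatorname{dist}(1,\pi))$ for $\pi\in P$. Here the
distance is Riemannian and left invariant, and $C$ is so large that $f$ is
integrable. The set where the sum of $f$ over the orbit is finite is
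$P$-invariant, hence of the form $J(D)$. On this set, choose in each orbit the
first point, for the lexicographic order, at which $f$ is maximal. This gives
(i). For (ii), choose one point of $Y$ in each orbit which meets $Y$ in a
finite set. The integral of the orbit sum of $f$ over the chosen points is at
most $\int_Jf$, so they form a null set.
\end{proof}

We write $\Omega(E)$ for the image of $J(E)$ when $E\subset D$.

Fix a point $x$. Place each point $y=\gamma x$ of its orbit at
\[
(t_y,p_y)=\bigl(-c(\gamma,x),\nabla c(\gamma,x)\bigr)\in\R\times\R^q .
\]
A change of $x$ within the orbit acts on this picture by an affine map. Every
simplex of $w$ now gives an affine simplex of $\R^{q+1}$. Along an edge
$(y,y')$ in $\cK$, both $t_{y'}-t_y$ and $e^{t_y}(p_{y'}-p_y)$ are bounded. By
\eqref{e:act} there is therefore a constant $C_0$ such that:
\begin{equation}\label{e:near}
\parbox{10.5cm}{if $\theta$ lies above $x$ and $(t(\theta),p(\theta))$ lies in
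one of these affine simplices, then the points of $\cG\theta$ above its
vertices lie in $Z_{C_0}$.}
\end{equation}

\begin{propdef}\label{p:deg}
For $x\in D$ the image of $w$ is a locally finite polyhedral cycle of top
dimension in $\R^{q+1}$. Its multiplicity is thus constant almost everywhere,
and is called the \emph{degree} $\deg(x)$. With a suitable orientation of
$\R^{q+1}$, the degree is an integrable $P$-invariant function on $\Omega$, and
\[
\gv(E)=\int_{\Omega(E)}\deg\qquad\text{for saturated }E\subset D .
\]
\end{propdef}

\begin{proof}
Local finiteness follows from \eqref{e:near} and Proposition \ref{p:hopf}(i).
Orient $\R^{q+1}$ by the coordinates $(-t,p)$. Expanding a determinant along
its first column, we find that the signed volume of an affine simplex is the
value of the cochain
\[
\frac1{(q+1)!}\sum_{i=0}^q(-1)^i(dc)^{\cup i}\cup c\cup(dc)^{\cup(q-i)} .
\]
By \eqref{e:comm} this is cohomologous to $c\cup(dc)^{\cup q}/q!$. Write the
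signed volume as the integral in $(t,p)$ of the signed indicator function of
the simplex. Then $\gv(E)$ is the integral over $J(E)$ of a bounded function
supported in $Z_{C_0}$. The sum of this function over an orbit is the degree.
\end{proof}

\begin{prop}\label{p:cross}
Let $\theta\in J(D)$ have non-zero degree, and let $b\in\R^q$. There are
distinct points $\theta_0,\dots,\theta_N$ of $\cG\theta$ such that
$\theta_{j+1}=g_j\theta_j$ with $g_j\in\cK$, such that each $\theta_j$
satisfies $\theta_jn_{sb}\in Z_{C_0}$ for some $s\in[0,1]$, and such that
$\theta_0\in Z_{C_0}$ and $\theta_Nn_b\in Z_{C_0}$.
\end{prop}

\begin{proof}
The points $\theta n_{sb}$, $0\le s\le1$, describe a segment in $\R^{q+1}$.
Finitely many simplices of $w$ meet it. Call two of them adjacent if they have
a common vertex in the orbit. Let $w'$ be the part of $w$ formed by those which
can be reached, through adjacent ones, from a simplex containing the first end
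of the segment. The image of $\partial w'$ misses the segment, so the
multiplicity of $w'$ is constant near it. Near the first end this multiplicity
is the degree. Hence some simplex of $w'$ contains the second end. Follow the
vertices along a chain of adjacent simplices, erase the loops, and apply
\eqref{e:near}.
\end{proof}

\section{Vey paths.}\label{s:paths}

For points $\xi_1,\dots,\xi_{q+1}$ of an orbit in $\cA$, above
$y_1,\dots,y_{q+1}$, choose a point $(x,p)$ of the same orbit. Let
$\chi(\xi_1,\dots,\xi_{q+1})$ be the signed indicator function, evaluated at
$p$, of the simplex of $\R^q$ with vertices $p_{y_i}$. It does not depend on
the choice. On almost every orbit $\chi$ is a $q$-cocycle, so that
\[
\zeta(\xi_0,\xi_1)=\sum_{\xi_2,\dots,\xi_{q+1}}
w(y_0,\dots,y_{q+1})\,\chi(\xi_1,\dots,\xi_{q+1})
\]
is a $1$-cycle. It is bounded, and supported on edges of $\cK$ along which $p$
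is bounded. The cochain $(dc)^{\cup q}/q!$ is the signed volume of the simplex
just considered. Hence
\begin{equation}\label{e:flow}
\gv(E)=\int_{E\times\R^q}\ \sum_{\xi_1}c(y_0,y_1)\,\zeta(\xi_0,\xi_1)\,d\xi_0 .
\end{equation}

Give the edge $(\xi,\xi')$ the weight
$\max(\zeta(\xi,\xi')-\zeta(\xi',\xi),0)$. At each point the incoming and
outgoing weights have the same sum. They thus define a stationary Markov chain,
that is, a finite measure $m=\int m_\xi\,d\xi$ on paths
$e=(\xi_n)_{n\in\mathbb Z}$ which is invariant under the shift $F$. Here
$m_\xi$ is carried by the paths with $\xi_0=\xi$ and has bounded mass. The sum
of the $m_\xi$ over a typical orbit is itself $F$-invariant.

Write $\xi_n=(x_n,p_n)$, $x(e)=x_0$ and $p(e)=p_0$. By the ergodic theorem,
$\lambda(e)=\lim_{|n|\to\infty}c(x_0,x_n)/n$ exists almost everywhere. By
\eqref{e:flow}, $\gv(E)$ is the integral of $\lambda$ over the paths lying
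above $E$.

\begin{defn}
Discard the paths with $\lambda=0$ and reverse those with $\lambda>0$. The
resulting paths, for which $\lambda<0$, are the \emph{Vey paths}. They form a
space $\Sigma$, and $\Sigma(E)$ denotes its part above $E$.
\end{defn}

The properties of $m$ listed above persist, and
\begin{equation}\label{e:null}
m(\Sigma(E))=0\quad\Longrightarrow\quad\gv(E)=0 .
\end{equation}

Let $\gamma_n$ be the composite of the extensions of the first $n$ arrows of
$e$, and put $A_n=D\gamma_n(x_0)$. Let $\Sigma_L$ be the set of paths for which
every $\gamma_n$, $n\geq0$, is defined on $B(x_0,1/L)$ and satisfies
$|\gamma_n'|\le Le^{-n/L}$ there. Almost every Vey path lies in some
$\Sigma_L$. Indeed $|A_n|$ decreases exponentially, and the oscillation of
$\log|\gamma_n'|$ on a ball is at most a constant times the sum of the
diameters of its first $n$ images. If the ball is small enough, this
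oscillation stays below $1$ by induction.

For $e\in\Sigma_L$, with $L$ a minimal integer, put $I(e)=B(x_0,1/L)$. On this
ball consecutive maps $A_n^{-1}(\gamma_n-x_n)$ differ by $O(|A_n|)$. So they
converge to a conformal embedding $\varphi_e$, and near $x_0$ we have
\begin{equation}\label{e:lin}
\varphi_{F^ne}\circ\gamma_n=A_n\varphi_e,\qquad
\nabla\log|\varphi_e'|(x_0)=p(e).
\end{equation}
The second formula follows from \eqref{e:act}, because the $p_n$ are bounded.

\begin{prop}\label{p:paths}
\begin{itemize}
\item[(i)] Let $E\subset T$ be Borel. For almost every $e$ with $x(e)\in E$,
and almost every $x'\in I(e)$, there are $L$ and infinitely many $n>0$ such
that $F^ne\in\Sigma_L$, $x_n\in E$ and $\gamma_nx'\in E$.
\item[(ii)] Let $Y\subset\Sigma$ be invariant, and let $W$ be an open set with
$m\{e\in Y:x(e)\in W\}>0$. Then $W$ contains a ball $B$ with the same property
and with a \emph{contraction}: an element $f\in\cG$ sending $\overline B$ into
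$B$, with $|f'|\le1/2$.
\item[(iii)] If $\cA$ has an invariant Borel section above a saturated set $E$,
then $m(\Sigma(E))=0$.
\item[(iv)] An invariant Borel field $s$ of traceless symmetric endomorphisms
of the tangent spaces of $T$ vanishes at $x(e)$ for almost every $e$.
\end{itemize}
\end{prop}

\begin{proof}
(i) Up to a null set, $E$ is a countable union of subsets $E'$ on which the
density of $E$ in small balls tends to $1$ uniformly. Almost every
$e\in\Sigma_L$ with $x(e)\in E'$ returns infinitely often to the set of such
paths. As $\gamma_n$ has bounded distortion, the measure of
$I(e)\setminus\gamma_n^{-1}E$ tends to $0$ along these returns.

(ii) Choose $L$ and a ball $B$ of radius less than $1/4L$, with
$\overline B\subset W$, whose concentric half contains $x(e)$ for a set of
$e\in Y\cap\Sigma_L$ of positive measure. Take $f=\gamma_n$ for a late return
of such a path to this half.

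(iii) If $\bar p$ is the section, then
$|p(e)-\bar p(x_0)|=|A_n|\,|p_n-\bar p(x_n)|$. By recurrence, the right side
tends to $0$ along a subsequence. So $\xi_0$ lies on the graph of $\bar p$,
which is null.

(iv) Apply (i) to a compact set $E$ on which $s$ is continuous. Along the times
obtained, $s(\gamma_nx')-s(x_n)\to0$ and
$A_n^{-1}D\gamma_n(x')\to D\varphi_e(x')$. Invariance gives
\[
s(x')=D\varphi_e(x')^{-1}\,s(x_0)\,D\varphi_e(x')
\qquad\text{for almost every }x'\in I(e).
\]
The law of $p(e)$ given $x_0$ has no atom. So this formula also holds for a
second path $e'$ above $x_0$ with $b=p(e)-p(e')\ne0$. By \eqref{e:lin}, the
derivative of $D\varphi_e$ at $x_0$ in a direction $u$ is
$(p\cdot u)I+u\,{}^tp-p\,{}^tu$, where $p=p(e)$. Differentiating the two
expressions for $s$, we see that $s(x_0)$ commutes with all the matrices
$u\,{}^tb-b\,{}^tu$. These generate $\mathfrak{so}(q)$. So $s(x_0)$ is scalar,
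hence zero. Lusin's theorem concludes.
\end{proof}

\section{The recurrent part.}\label{s:rec}

Let $\fs$ be the sheaf of conformal vector fields whose local flows lie in
$\bG$. By the product formulas for the flows of sums and brackets, it is a
sheaf of real Lie algebras. It is invariant under $\bG$ and closed under
locally uniform limits. Let $\fs(x)\subset\R^q$ be the space of values at $x$
of its germs. This field of subspaces is invariant. It is Borel, being
continuous on each set where its dimension is constant.

\begin{prop}\label{p:rec}
For almost every $e\in\Sigma(T\setminus D)$, the point $x(e)$ lies in $V$.
\end{prop}

\begin{proof}
\emph{Step 1. Let $Y\subset\Sigma(T\setminus D)$ be invariant and of positive
measure. There is a ball $W$ with $m\{e\in Y:x(e)\in W\}>0$, and there are
elements $\phi_k\ne\id$ of $\cG$, defined on $W$, which tend to the identity.}

Choose $L$ with $m(Y\cap\Sigma_L)>0$. After removing a null set, $x(e)$ lies in
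the support $K$ of the projection of $m|Y\cap\Sigma_L$ for all
$e\in Y\cap\Sigma_L$. By the ergodic theorem there are $\eta>0$, $n_0>2/\eta$
and a subset $Y'\subset Y$ of positive measure whose paths satisfy:
\begin{itemize}
\item for $n\ge n_0$, at least $\eta n$ integers $k\in[n,2n]$ have
$F^{-k}e\in\Sigma_L$;
\item for $k\ge n_0$, both $c(x_0,x_k)$ and $c(x_{-k},x_0)$ are at most
$-\eta k$.
\end{itemize}
We may also assume that $\{\xi:m_\xi(Y')\ge\eta\}$ has positive measure. By
Proposition \ref{p:hopf}(ii), a typical point $(x,p)$ of this set has in its
orbit infinitely many points $\xi^j=(x^j,p^j)$ of the same set with
$|c(x^j,x)|\le1$.

Fix $N$, and then take $n$ large. Consider the pairs $(e,k)$ such that
$e\in Y'$ starts at one of $\xi^1,\dots,\xi^N$, $k\in[n,2n]$, and
$e'=F^{-k}e\in\Sigma_L$. Their total mass is at least $N\eta^2n$. The numbers
$c(x(e'),x)$ lie in an interval $[-Cn,-\eta n+1]$. So for some $\tau$ the pairs
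with $c(x(e'),x)\in[-\tau-1,-\tau]$ have mass at least $\eta^2N/2C$. A given
$e'$ comes from at most $2n_0$ pairs, by the second condition on $Y'$, and the
$m_\xi$ have bounded mass. Therefore these paths $e'$ have at least $\eta'N$
distinct starting points $x'$, where $\eta'>0$ does not depend on $N$.

For large $n$, the arrow from such a point $x'$ to $x$ extends to an element
$\beta\in\cG$ defined on $B(x',1/L)$. Indeed it is $\gamma_k$, whose image is
small, followed by one of $N$ fixed maps. By (K), the maps
$u\mapsto e^\tau(\beta(x'+u)-x)$ lie in a fixed compact family of embeddings.
As $N\to\infty$ we can therefore select two of them, $\beta_1$ and $\beta_2$,
whose rescalings have a common limit along a subsequence, and whose distinct
base points $x_1'$, $x_2'$ tend to a common point of $K$. On a fixed ball $W$
about that point, $\beta_2^{-1}\beta_1$ tends to the identity. It is not the
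identity, since it sends $x'_1$ to $x'_2$.

\smallskip
\emph{Step 2. For almost every $e\in\Sigma(T\setminus D)$ we have
$\fs(x(e))=\R^q$.}

Suppose that $Y=\{e\in\Sigma(T\setminus D):\fs(x(e))=0\}$ has positive measure,
and take $W$ and $\phi_k$ from Step 1. If elements
$\psi_k=\id+\varepsilon_kX_k$ of $\cG$ satisfy $\varepsilon_k\to0$ and
$X_k\to X$ on a ball, then $\psi_k^{[t/\varepsilon_k]}$ converges to the local
flow of $X$. So $X$ is a section of $\fs$.

If $q\ge3$, the $\phi_k$ tend to $1$ in $G$. A subsequence of them gives a
non-zero M\"obius field $X$ on $W$. It vanishes only on a null set, which
contradicts the choice of $Y$.

If $q=2$, take a ball $B\subset W$ and a contraction $f$ from Proposition
\ref{p:paths}(ii). Use a Koenigs coordinate $z$, in which $f(z)=\mu z$. On a
small disc write $\phi_k(z)-z=\sum a_{k,j}z^j$, and let $\eta_k$ be the
supremum of the modulus of this function. Passing from $\phi_k$ to
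$f^{-l}\phi_kf^l$ multiplies $a_{k,j}$ by $\mu^{l(j-1)}$. There are three
cases.
\begin{itemize}
\item If $a_{k,0}\ne0$ for infinitely many $k$, choose $l$ with
$|a_{k,0}\mu^{-l}|$ comparable to $\sqrt{\eta_k}$. We obtain a constant field.
\item If $a_{k,0}=0$ and $a_{k,1}\neq0$ for infinitely many $k$, let $l$ grow
fast with $k$. We obtain a linear field.
\item Otherwise some $\phi_k$ is tangent to the identity at $0$. Keep it fixed
and let $l\to\infty$. We obtain a field $az^j\partial_z$ with $j\geq2$.
\end{itemize}
In each case $\fs$ has a non-zero germ at $0$. Pulling it back by a power of
$f$, we get $\fs(y)\ne0$ for almost every $y\in B$. This is again a
contradiction.

So $\fs(x(e))\ne0$ almost everywhere. Apply Proposition \ref{p:paths}(iv) to
the traceless part of the orthogonal projection onto $\fs(x)$. It gives
$\fs(x(e))=\R^q$.

\smallskip
\emph{Step 3. Conclusion.}

Let $W$ be the open set where $\fs(x)=\R^q$. Suppose that
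$Y=\Sigma(W\setminus V)$ has positive measure, and take $B\subset W$ and $f$
from Proposition \ref{p:paths}(ii). Choose a conformal coordinate on $B$ in
which $f$ is a linear similarity. Let $X$ be a germ of $\fs$ at $0$. Along a
sequence of $l$ for which the rotation part of $f^l$ tends to $I$, the fields
$|f'|^l(f^l)^*X$ converge on $B$ to the constant field $X(0)$. So $\fs$
contains the algebra $\mathfrak t$ of translations on $B$, and its stalks on
$B$ are translates of one another.

We claim that either $\fs$ contains all M\"obius fields on $B$, or
$\mathfrak t$ is preserved by every arrow of $\cG$ between points of $B$.

If $q\ge3$, the stalk $\fs_0$ is a subalgebra of the Lie algebra $\mathfrak g$
of $G$. If it consists of infinitesimal similarities, then $\mathfrak t$ is the
set of its elements that are nilpotent in $\mathfrak g$, and is therefore
preserved. If not, some $g\in\exp\fs_0$ moves $\infty$. Then $\fs_0$ contains
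the nilradicals $\mathfrak t$ and $g_*\mathfrak t$ of two opposite parabolic
subalgebras, and these generate $\mathfrak g$.

If $q=2$, consider the invariant sheaf of complex Lie algebras
$\mathfrak a=\fs\cap i\fs$, which contains $\partial_z$. The lowest monomial of
a germ $X\in\mathfrak a_0$ is a limit of complex multiples of the $(f^l)^*X$.
By induction every monomial of $X$ lies in $\mathfrak a_0$. Taking brackets
with $\partial_z$, we see that $\mathfrak a_0$ either contains $\partial_z$,
$z\partial_z$ and $z^2\partial_z$, or equals $\C\partial_z$, or equals
$\C\partial_z+\C z\partial_z$. In the last two cases $\mathfrak t$ is
$\mathfrak a_0$ or its derived algebra, and is preserved. This proves the
claim.

If $\mathfrak t$ is preserved, the arrows of $\cG$ between points of $B$ are
affine in our coordinate. The coordinate then defines an invariant section of
$\cA$ above the saturation of $B$, contrary to Proposition \ref{p:paths}(iii).

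So $\fs$ contains all M\"obius fields on $B$. Since $B$ and $P$ are connected,
every germ of a M\"obius map between points of $B$ is a product of germs of
their local flows, and lies in $\bG$. Let $\kappa$ be the inverse of the
coordinate. The maps $\kappa g$, $g\in G$, define a $G$-invariant
$\bG$-structure on $S^q$. Hence $B\subset V$, which contradicts the choice of
$Y$. In view of Step 2 the proposition follows.
\end{proof}

\section{The wandering part.}\label{s:wander}

We shall use Mautner's lemma \cite{Z}. In a unitary representation of $P$, a
vector fixed by the dilations is fixed by all $n_b$. In a unitary
representation of $G$, such a vector is fixed by $G$.

\begin{prop}\label{p:wander}
The degree vanishes almost everywhere on $D\setminus V$.
\end{prop}

\begin{proof}
Otherwise there is a saturated set $X\subset D\setminus V$ of positive measure
on which the degree has constant sign and is bounded away from $0$. By
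Proposition \ref{p:deg}, $\Omega(X)$ has finite measure and $\gv(X)\neq0$. By
\eqref{e:null}, $m(\Sigma(X))>0$. We shall find a point of $X$ in $V$.

Let $\widehat\Sigma$ be the space of pairs $\he=(e,\theta)$, where
$e\in\Sigma(X)$ and $\theta\in J$ lies above $\xi_0$, taken modulo the shift
$(e,\theta)\mapsto(Fe,\gamma_1\theta)$. Along an orbit of the shift, $t$ runs
from $+\infty$ to $-\infty$ by bounded steps. So $m\times dt\,dR$ induces a
finite measure on $\widehat\Sigma$, invariant under rotations and dilations.
Its image in $\Omega(X)$ is absolutely continuous. By Mautner's lemma the set
where its density is positive is $P$-invariant up to a null set. After
shrinking $X$, the image is thus equivalent to the measure of $\Omega(X)$.

\smallskip
\emph{Step 1. A Vey path gives a $\cG$-structure on $\R^q$.}

For $\he=(e,\theta)$ put
$\iota_n=\varphi_{F^ne}^{-1}\circ A_nD\theta(0)$. By \eqref{e:lin},
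$\iota_n=\gamma_n\iota_0$ near $0$, and $\iota_0$ has the $2$-jet $\theta$.
Along the returns of $e$ to a set $\Sigma_L$, the maps $\iota_n$ are defined on
balls whose radii tend to infinity. By analytic continuation their changes of
charts lie in $\cG$. They define a $\cG$-structure $\sigma_{\he}$ on $\R^q$,
with a distinguished germ of chart $\iota_{\he}=\iota_0$ at $0$. The shift does
not change $\sigma_{\he}$, and changes $\iota_{\he}$ by an arrow of $\cG$. The
construction is equivariant under rotations and dilations.

Consider any $\cG$-structure $\sigma$ with a distinguished germ $\iota$ at $0$.
Let $\theta'\in J$ have the same $1$-jet as $\gamma\iota$, where
$\gamma\in\cG$. We denote by $r(\theta',\sigma)>0$ the supremum of the radii
$r$ such that the germ $\theta'^{-1}\gamma\iota$ extends to a conformal
embedding $\alpha:B(0,r)\to\R^q$ for which $\theta'\alpha$ is a chart of
$\sigma$. Then
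\[
r(\theta'a_\tau,a_\tau^*\sigma)=e^{-\tau}r(\theta',\sigma).
\]
Let $r(\he)$ be the minimum of $r(\theta',\sigma_{\he})$ over the finite set
$\cG\theta\cap Z_{C_0}$. This is a positive function on $\widehat\Sigma$.

\smallskip
\emph{Step 2. Change of the path.}

Fix $b\neq0$, and let $U_b$ be the complement in $S^q$ of the arc
$\{n_{sb}(\infty):0\le s\le1\}$. It is a connected open set of $\R^q$
containing $0$. We claim that for almost every $\omega\in\Omega(X)$, and almost
all $\he$ above $\omega$ and $\he'$ above $\omega n_b$,
\begin{equation}\label{e:change}
\sigma_{\he}=(n_b^{-1})^*\sigma_{\he'}\ \text{ on }U_b,
\qquad \iota_{\he'}=\gamma\,\iota_{\he}\,n_b ,
\end{equation}
where $\gamma$ is the arrow between the two base points.

Choose $C_1$ with $Z_{C_0}n_{b'}\subset Z_{C_1}$ for $|b'|\le1$. Let
$\nu(\omega)$ be the number of points of $\omega$ in $Z_{C_1}$. This function
is integrable, so the function
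\[
N_\tau(\omega)=\sum_{0\le k\le e^\tau|b|}\nu\bigl(\omega a_\tau n_{kb/|b|}\bigr)
\]
has integral $O(e^\tau)$ as $\tau\to\infty$. Also
$e^\tau r(\he a_\tau)\to\infty$ in measure, because dilations preserve the
finite measure of $\widehat\Sigma$. Hence there is a sequence of $\tau$ tending
to infinity along which, almost surely,
\[
e^{-2\tau}N_\tau(\omega)\to0,\qquad e^\tau r(\he a_\tau)\to\infty,\qquad
e^\tau r(\he'a_\tau)\to\infty .
\]

Apply Proposition \ref{p:cross} to $\omega a_\tau$ and the vector $e^\tau b$.
We obtain distinct points $\theta_0,\dots,\theta_N$ of $\omega$, with
$\theta_{j+1}=g_j\theta_j$ and $g_j\in\cK$, such that
\[
\theta_jn_{s_jb}a_\tau\in Z_{C_0}\ \ (0\le s_j\le1),\qquad
\theta_0a_\tau\in Z_{C_0},\qquad\theta_Nn_ba_\tau\in Z_{C_0}.
\]
In particular $N<N_\tau(\omega)$.

On a compact subset of $U_b$ the maps $n_{s_jb}^{-1}$ are uniformly bounded,
with bounded distortion. There $|\theta_j'|$ is comparable to $e^{-\tau}$, and
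$\theta_j$ takes values within $O(e^{-\tau})$ of $\theta_j(0)$. Now regard
$g_j$ as a map. It differs from its osculating M\"obius map by $O(e^{-3\tau})$
on this image. Consequently
\[
\theta_{j+1}^{-1}\circ g_j\circ\theta_j=\id+O(e^{-2\tau})
\]
on compact subsets of $U_b$. Since $Ne^{-2\tau}\to0$, the composite
$k=\theta_N^{-1}g_{N-1}\cdots g_0\theta_0$ is eventually defined on every
compact subset of $U_b$, and tends to the identity.

Both $r(\theta_0,\sigma_{\he})$ and $r(\theta_Nn_b,\sigma_{\he'})$ tend to
infinity. The corresponding embeddings $\alpha$ and $\alpha'$ tend to the
identity, by (K). Let $Q$ be a connected, relatively compact open subset of
$U_b$ containing $0$. For large $\tau$ the map
$\Phi=\alpha'^{-1}n_b^{-1}k\alpha$ is defined on $Q$, tends to $n_b^{-1}$, and
satisfies
\[
(\theta_Nn_b\alpha')\circ\Phi=g_{N-1}\cdots g_0\circ(\theta_0\alpha).
\]
So $\Phi^*\sigma_{\he'}=\sigma_{\he}$ on $Q$. The isotropy being trivial, the
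germ of $\Phi$ at $0$ is $\iota_{\he'}^{-1}\gamma\iota_{\he}$. Thus $\Phi$ does
not depend on $\tau$, and $\Phi=n_b^{-1}$. This proves \eqref{e:change}.

\smallskip
\emph{Step 3. A typical point gives a $\cG$-structure on $S^q$.}

Fix a typical $x\in X$ and put $y_p=n_p(\infty)$. Each $\he$ above the class of
$\ell_xn_p$ gives a structure $(n_p^{-1})^*\sigma_{\he}$ on
$S^q\setminus\{y_p\}$. By \eqref{e:change} and Fubini's theorem, two typical
such structures, for $p$ and $p'$, agree outside the arc corresponding to the
segment $[p,p']$. Their distinguished germs, brought back to $x$, coincide.

Compare the two structures with a third one, for $p''$ in a countable dense set
of typical values. As $q\ge2$, any point other than $p$ and $p'$ is avoided by
one of the broken lines $p,p'',p'$. So the two structures agree outside
$\{y_p,y_{p'}\}$. They glue to a $\cG$-structure $\sigma_x$ on $S^q$, with a
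distinguished germ $\iota_x$ whose $2$-jet is $\ell_x$. Almost all the
structures considered are restrictions of $\sigma_x$.

For $\theta=\ell_x\pi$ put $\sigma_\theta=\pi^*\sigma_x$ and
$\iota_\theta=\iota_x\pi$. This family is characterized by the fact that
$\sigma_{\theta\pi}$ extends $\sigma_{\he}$, with corresponding germs, for
almost all $\pi\in P$ and almost all $\he$ above the class of $\theta\pi$.
After removing a null set from $X$, we therefore have
\begin{equation}\label{e:equiv}
\sigma_{\gamma\theta\pi}=\pi^*\sigma_\theta,\qquad
\iota_{\gamma\theta\pi}=\gamma\,\iota_\theta\,\pi\qquad(\gamma\in\cG,\ \pi\in P).
\end{equation}

\smallskip
\emph{Step 4. Change of the point.}

For $g\in G$ with $g(0)$ near $0$, let $\theta_g\in J$ be the $2$-jet of
$\iota_xg$. We claim that there is a point $x\in X$ such that
\begin{equation}\label{e:const}
\sigma_{\theta_g}=g^*\sigma_x\qquad\text{for almost every value of $g(0)$ near }0 .
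\end{equation}

Choose $\rho>0$ such that $E=\{x\in X:r(\ell_x,\sigma_x)>\rho\}$ contains
$x(e)$ for a set of paths of positive measure. Let $e$ be a typical such path.
Put $x=x(e)$ and $\theta=\ell_xn_{p(e)}$, so that $\iota_\theta=\varphi_e^{-1}$.
Take $x'\in I(e)$ and a sequence of times $n$ as in Proposition
\ref{p:paths}(i). Put $u=\varphi_e(x')$ and $x'_n=\gamma_nx'\in E$, and let
$\theta'$ be the $2$-jet of $\varphi_e^{-1}\ell_u$.

Write $\gamma_n\theta'=\ell_{x'_n}\pi_n$ with $\pi_n\in P$. The definition of
$\varphi_e$ shows that $A_n^{-1}\pi_n\to1$ in $G$, and that
$x'_n=x_n+A_n(u+o(1))$. Since $x_n'\in E$, the germ $\iota_{x'_n}$ extends to a
chart $\ell_{x_n'}\alpha_n$ of $\sigma_{x_n'}$ on $B(0,\rho)$. By
\eqref{e:equiv}, $j_n=\ell_{x'_n}\alpha_n\pi_n$ is a chart of $\sigma_{\theta'}$
which extends $\gamma_n\iota_{\theta'}$. By (K), uniformly for $y$ in compact
sets of $\R^q$,
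\[
j_n(y)=x_n+A_n\bigl(u+y+o(1)\bigr),\qquad
\iota_n(y)=x_n+A_n\bigl(y+o(1)\bigr),
\]
where the $\iota_n$ are the charts of $\sigma_\theta$ from Step 1. Hence
$\iota_n^{-1}j_n\to\ell_u$. The germ of $\iota_n^{-1}j_n$ at $0$ is
$\varphi_e\iota_{\theta'}$, which does not depend on $n$. So
$j_n=\iota_n\ell_u$ on any given ball for large $n$, and
$\sigma_{\theta'}=\ell_u^*\sigma_\theta$ on $\R^q$.

This says that $\sigma_{\theta_g}=g^*\sigma_x$ outside the point
$g^{-1}(y_{p(e)})$, for $g=n_{p(e)}\ell_u$. By \eqref{e:equiv} the same holds
for all $g$ with the same value $g(0)$. Now repeat the argument with a second
typical path above $x$, with a different value of $p$. The exceptional point
changes, and \eqref{e:const} follows.

\smallskip
\emph{Step 5. The lattice.}

Let $\Lambda$ be the closure of the group of elements of $G$ preserving
$\sigma_x$. It preserves the $\bG$-structure generated by $\sigma_x$. Let
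$X'\subset X$ be the saturation of the set of points near $x$ above which
\eqref{e:const} holds. If $\theta_g$ and $\theta_{g'}$ lie above such points
and in the same orbit, then $g^*\sigma_x=g'^*\sigma_x$, so
$\Lambda g=\Lambda g'$. We thus get a $P$-equivariant map
\[
\Omega(X')\longrightarrow\Lambda\backslash G .
\]
The map $g\mapsto\theta_g$ preserves Haar measure. So the image of the measure
of $\Omega(X')$ is a non-zero, finite, $P$-invariant and absolutely continuous
measure on $\Lambda\backslash G$. Its square root is a $P$-invariant vector in
the unitary representation of $G$ on half-densities. By Mautner's lemma the
measure is $G$-invariant.

By Borel's density theorem \cite[Theorem 3.2.5]{Z}, the Lie algebra of
$\Lambda$ is an ideal of the simple algebra $\mathfrak{so}(q+1,1)$. So
$\Lambda$ is a lattice or $\Lambda=G$. In both cases $\sigma_x$ defines a
hyperbolic morphism. Its image contains $x=\iota_x(0)$, contrary to the choice
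of $X$.
\end{proof}

\section{The structure theorem.}

We can now prove Theorem A.

\begin{thm}\label{t:A}
For every conformal atlas $\cG$ of dimension $q\ge2$, the open set $V(\cG)$
carries the Godbillon--Vey class.
\end{thm}

\begin{proof}
Fix $z$ and restrict the atlas as in Convention \ref{conv}. This can only make
$V$ smaller. Let $E$ be a saturated Borel set disjoint from $V$. Proposition
\ref{p:rec} and \eqref{e:null} give $\gv(E\setminus D)=0$. Propositions
\ref{p:wander} and \ref{p:deg} give $\gv(E\cap D)=0$.
\end{proof}

\begin{cor}\label{c:min}
If a transversely conformal foliation of codimension $q\ge2$ has $GV\neq0$,
then there is a hyperbolic morphism to its space of leaves. If the foliation is
minimal, this morphism is onto.
\end{cor}

\section{Application to homeomorphisms.}

A continuous equivalence between two \'etale atlases is a fraction whose two
terms are \'etale. Cut the base of the middle groupoid into small open sets,
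which are charts for both atlases. We then get atlases $\cG$ on $T$ and $\cG'$
on $T'$, smoothly equivalent to the given ones, and a homeomorphism
$h:T\to T'$ with $\cG'=h\cG h^{-1}$. After reflecting some charts, $h$
preserves the orientation. A homeomorphism sending leaves to leaves gives this
situation for the holonomy pseudogroups, compatibly with the classifying maps.

\begin{thm}\label{t:mostow}
If $\cG$ and $\cG'$ are conformal atlases, then $h$ is conformal on $V(\cG)$.
\end{thm}

\begin{proof}
The conformal maps $g$ such that $hgh^{-1}$ is conformal form a pseudogroup
which is closed under limits. It therefore contains $\bG$. Let $\sigma$ be a
$\bG$-structure on $S^q$, invariant under a lattice $\Lambda$. The maps
$h\kappa$, for $\kappa$ a chart of $\sigma$, have conformal changes of charts.
They define a second $\Lambda$-invariant conformal structure on the topological
sphere. This structure is standard: use uniformization if $q=2$, and the
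developing map, which is a covering, if $q\ge3$. So there is a homeomorphism
$H$ of $S^q$ such that all the maps $h\kappa H^{-1}$ are conformal.

The group $H\Lambda H^{-1}$ is a discrete subgroup of $G$. A discrete group is
a lattice if and only if every point of $S^q$ is a conical limit point or a
bounded parabolic point \cite{Bw}. This condition is topological, so
$H\Lambda H^{-1}$ is a lattice. Since $q+1\ge3$, the theorem of Mostow and
Prasad \cite{Ms,Pr} shows that conjugation by $H$ is induced on $\Lambda$ by a
M\"obius map. This map agrees with $H$ at the attracting fixed points of the
elements of $\Lambda$, which are dense. Hence $H$ is a M\"obius map, and $h$ is
conformal on the image of each chart $\kappa$.
\end{proof}

Together with Theorem \ref{t:A}, this proves Theorem B(i). It does not yet give
(ii), because the derivative of $h$ may degenerate at the boundary of $V$,
which can be very irregular. The next statement removes this difficulty.

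\begin{prop}\label{p:cut}
Let $\cG$ be a conformal atlas on a bounded open set $T\subset\R^q$, and let
$O$ be an open saturated set. There is a smooth function $f$ on $O$ such that
the cocycle $u$, equal to $c+\delta f$ on $O$ and to $0$ elsewhere, is locally
Lipschitz. Moreover $\Psi_O(c,\dots,c)=\Psi(u,\dots,u)$.
\end{prop}

\begin{proof}
Let $\Delta(y)$ be the distance from $y$ to $\R^q\setminus O$. Choose a smooth
function $\psi\ge0$ on $[0,\infty)$, supported in $[0,1/4]$, with $\psi(0)>0$.
Put
\[
\varrho(x)=\int_O\psi\Bigl(\frac{|x-y|^2}{\Delta(y)^2}\Bigr)
\frac{dy}{\Delta(y)^{q+1}},\qquad f=\log\varrho .
\]
Only points $y$ with $|x-y|\le\Delta(x)$ and $\Delta(y)$ comparable to
$\Delta(x)$ contribute. So $\varrho$ is smooth and comparable to $1/\Delta$,
and $|\nabla\varrho|=O(\Delta^{-2})$.

Let $g\in\cG$ be defined near a point of $T\setminus O$, and let $x\in O$ be
close to that point. Since $O$ is saturated,
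$\Delta(gy)=|g'(y)|\Delta(y)(1+O(\Delta))$. A change of variable gives
\[
|g'(x)|\,\varrho(gx)=\int_O\psi\Bigl(\frac{|gx-gy|^2}{\Delta(gy)^2}\Bigr)
\frac{|g'(x)|\,|g'(y)|^q}{\Delta(gy)^{q+1}}\,dy .
\]
On the region concerned, $g$ is the similarity tangent to it at $y$, up to
errors $O(\Delta^2)$ in value and $O(\Delta)$ in derivative. So the integrand
differs from that of $\varrho(x)$ by $O(\Delta^{-q})$, and the gradients in $x$
differ by $O(\Delta^{-q-1})$. Thus $|g'|\,\varrho\circ g-\varrho$ is bounded,
with gradient $O(1/\Delta)$. It follows that
$u=\log(|g'|\,\varrho\circ g/\varrho)$ is $O(\Delta)$ and has bounded gradient.
Its extension by zero is therefore locally Lipschitz.

By Proposition \ref{p:sym}(ii), $\Psi_O(c,\dots,c)=\Psi(u,c,\dots,c)$. By
symmetry we may move $u$ to the last place. As $du=0$ almost everywhere outside
$O$, the integral is then again one over $O$, and the new first argument $c$
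may be replaced by $u$. Repeating this, we reach $\Psi(u,\dots,u)$.
\end{proof}

\begin{proof}[Proof of Theorem B(ii)]
Fix $z$ and restrict both atlases to corresponding bounded open sets. Let $O$
be the open saturated set on which $h$ is conformal. By Theorems \ref{t:A} and
\ref{t:mostow}, applied to $h$ and to $h^{-1}$, the sets $O$ and $h(O)$ carry
the two classes. Let $u$ and $u'$ be the cocycles given by Proposition
\ref{p:cut} for $O$ and $h(O)$. Up to the same constant factor, the values of
the two classes on $z$ are $\Psi(u,\dots,u)$ and $\Psi'(u',\dots,u')$, where
$\Psi'$ refers to $\cG'$.

The cocycle $h^*u'$ is continuous, smooth on $O$, and zero elsewhere. The
$q$-th power of its gradient has a finite integral over the part of any compact
set lying in $O$, because this integral is conformally invariant. The
truncations $\operatorname{sign}(h^*u')\max(|h^*u'|-\varepsilon,0)$ are locally
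Lipschitz, converge uniformly, and have gradients locally bounded in $L^q$. So
$h^*u'$ is admissible, and its differential vanishes almost everywhere outside
$O$.

Since $h$ is a diffeomorphism on $O$, it identifies the cocycles of measures
$h^*u'\cup(dh^*u')^{\cup q}$ and $u'\cup(du')^{\cup q}$. By fact (c) of section
\ref{s:measure},
\[
\Psi'(u',\dots,u')=\Psi(h^*u',\dots,h^*u').
\]
Finally $h^*u'-u$ is the coboundary of the Borel function equal to
$f'\circ h-f+\log|h'|$ on $O$ and to $0$ elsewhere, where $f$ and $f'$ are the
two functions of Proposition \ref{p:cut}. Proposition \ref{p:sym}(iii)
concludes.
\end{proof}

\begin{proof}[Proof of Theorem C]
Now $\cG$ and $\cG'$ are arbitrary smooth pseudogroups, with Jacobian cocycles
$v$ and $v'$. Since $h\in W^{1,q}_{\rm loc}$, the cocycle $h^*v'$ is
admissible. An orientation preserving homeomorphism of this class has a
Jacobian $J_h\geq0$ and satisfies the change of variable formula \cite{HeK}. So
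$h$ identifies the cocycles of measures built from $h^*v'$ and from $v'$. By
hypothesis $J_h>0$ almost everywhere, and the chain rule gives
$h^*v'-v=\delta\log J_h$. Apply fact (c) and Proposition \ref{p:sym}(iii).
\end{proof}

\begin{rem}
\begin{itemize}
\item[(i)] One may also call a foliation transversely conformal when its
holonomy preserves a conformal class of metrics which need not be flat. On
closed manifolds Theorem B(ii) holds in this sense too. For $q=2$ use
isothermal coordinates. For $q\ge3$, such a foliation of a closed manifold is
Riemannian or transversely M\"obius, by a theorem of Zhukova \cite{Zh}.
Riemannian foliations have $GV=0$. A M\"obius foliation with $GV\ne0$ has a
contraction, by \eqref{e:null} and Proposition \ref{p:paths}(ii), so it is not
topologically conjugate to a Riemannian one.
\item[(ii)] Some hypothesis such as $GV\ne0$ is needed for rigidity. A Fuchsian
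surface group acting on $S^2$ is topologically conjugate to all its
quasi-Fuchsian deformations.
\end{itemize}
\end{rem}

\section{Application to the fundamental group.}

The fundamental group of a connected space of leaves, in the sense of van Est
and Haefliger, is functorial for fractions \cite{P}. That of $S^q/\Lambda$ is
$\Lambda$, since $q\geq2$.

\begin{thm}
Let $\cF$ be a transversely M\"obius foliation of codimension $q\ge2$ on a
connected manifold. Suppose that its holonomy pseudogroup $\cG$ is discrete, in
the sense that no sequence of non-trivial elements defined on a fixed ball
tends to the identity. If $GV(\cF)\ne0$, then the fundamental group of the
space of leaves contains a subgroup isomorphic to a lattice of $G$.
\end{thm}

\begin{proof}
Discreteness gives $\bG=\cG$. By Corollary \ref{c:min} there is an \'etale
morphism $S^q/\Lambda\dashrightarrow T/\cG$ with $\Lambda$ a lattice. It
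induces a homomorphism $\Lambda\to\pi_1(T/\cG)$. The transverse M\"obius
structure gives a representation $\pi_1(T/\cG)\to G$. It pulls back to a
M\"obius structure on $S^q$ compatible with the conformal structure, and the
only such structure is the standard one. So the composite $\Lambda\to G$ is
conjugate to the inclusion, and the first homomorphism is injective.
\end{proof}

\end{document}
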